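# Isospectral metrics with different local geometries in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Laplace spectrum does not determine the local geometry of a closed three-manifold. We first prove an isospectrality theorem in which the transplantation of eigenfunctions may depend on the eigenvalue (Chapter 1). It yields isospectral metrics with different maximal scalar curvature on the three-sphere, and explicit real analytic ones on the three-torus (Chapter 2). More generally, every compact connected manifold of dimension $n\ge3$ with an effective action of a two-torus carries isospectral metrics which are not locally isometric (Chapter 3). On each sphere $S^n$, $n\ge3$, there are also conformally equivalent pairs of this kind (Chapter 4).

**Contents**

Introduction
1. An isospectrality theorem for metrics which are not torus invariant
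2. Three-dimensional examples
3. Examples in all higher dimensions
4. Conformally equivalent examples on spheres

Bibliography

## Introduction

This paper brings the construction of isospectral, locally non-isometric manifolds down to dimension three. We obtain

- isospectral metrics with different maximal scalar curvature on $S^3$, on all three-dimensional lens spaces, on $S^2\times S^1$, and on $T^3$ (Chapter 2),
- isospectral, locally non-isometric metrics on $S^4$, $\mathbb CP^2$, $S^2\times S^2$, the ball $B^4$, and every other compact connected manifold of dimension at least four with an effective $T^2$-action (Chapter 3),
- conformally equivalent, isospectral, locally non-isometric metrics on $S^n$ for every $n\ge3$ (Chapter 4).

We call two compact Riemannian manifolds *isospectral* if their Laplacians $\Delta=-\operatorname{div}\operatorname{grad}$ on functions have the same eigenvalues with the same multiplicities. If there is a boundary, we require this for both Dirichlet and Neumann conditions. We call them *locally isometric* if every point of either manifold has a neighbourhood isometric to an open subset of the other.

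The classical isospectral manifolds of Milnor [11], Vignéras [19] and Sunada [15] come in pairs with a common Riemannian covering. The first pairs with different local geometries are due to Szabó [16] for manifolds with boundary, and to Gordon [3], [4] for closed manifolds. Gordon's method of torus actions led to isospectral metrics with different maximal scalar curvature on $S^4\times T^2$ [6] and to Schueth's simply connected examples [12]. In [13], Schueth lowered the dimension to four with metrics on $S^2\times T^2$.

Isospectral metrics on spheres were found by Gordon [5] and Szabó [17]. Schueth [14] then reached $S^5$ and the ball $B^6$. Conformally equivalent isospectral metrics which are locally isometric were constructed by Brooks and Gordon [2]. Locally non-isometric ones appear in [13], and Gordon and Schueth [7] obtained them on spheres, the smallest being $S^7$.

To our knowledge these dimensions have not been improved since. Lin, Schmidt and Sutton [9] pose the problem of whether the spectrum determines the local geometry of a closed manifold of dimension two or three, and they give positive results among locally homogeneous three-manifolds. We answer the three-dimensional question in the negative.

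**Main Theorem.** *Let $M$ be a compact connected manifold of dimension $n\ge3$ on which the torus $T^2$ acts smoothly and effectively. Then $M$ carries two isospectral smooth metrics which are not locally isometric. If $n=3$, their scalar curvatures have different maxima.*

*Given any $T^2$-invariant metric $g_0$, both metrics can be chosen arbitrarily $C^0$-close to $g_0$, and equal to $g_0$ outside an arbitrarily small neighbourhood of one orbit.*

For comparison, the round metrics on $S^3$ and $S^4$ are determined by their spectra [18].

In Chapter 1 we prove the isospectrality theorem behind all our examples. Like Gordon's method, it starts from the decomposition of functions into weight spaces of a torus action. Our metrics, however, are not invariant under the torus. They vary along the orbits with a single frequency, so the eigenvalue equation couples each weight space to two neighbours. We then use the classical fact that the phases of the off-diagonal entries of a Hermitian tridiagonal matrix can be changed at will by a diagonal unitary matrix. In Chapter 2 these phases depend on the eigenvalue.

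Chapter 2 contains the case $n=3$ of the Main Theorem. It also contains real analytic isospectral metrics on $T^3$ which have no isometric open subsets at all (Theorem 2.4). Chapter 3 treats $n\ge4$. In Chapter 4 we combine our metrics with the exchange of two copies of a pattern, an idea from [13, Chapter 4] and [7], to obtain conformally equivalent pairs.

We do not settle dimension two. On surfaces our theorem gives only isometric pairs (Remark 1.3(iii)). Ylinen [10] recently constructed non-isometric warped products with the same eigenvalues in each dimension $n\ge2$. These are assembled from the same two kinds of blocks in different orders, and we do not know of any isospectral closed surfaces which fail to be locally isometric.

## 1. An isospectrality theorem for metrics which are not torus invariant

We first prove the general theorem, and then prepare the coordinates in which it will be applied.

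### 1.1 Metrics with a single frequency

**Notation 1.1.** Let $M$ be a compact connected manifold, possibly with boundary. Let a torus $T$ with Lie algebra $\mathfrak t$ act smoothly on $M$, and fix a $T$-invariant smooth positive density $dV$. We identify elements of $\mathfrak t$ with the vector fields they induce.

(i) Let $\Lambda\subset\mathfrak t^*$ be the lattice of those $\xi$ for which $\exp Z\mapsto e^{i\xi(Z)}$ is a character of $T$. A function $u$ has *weight* $\xi\in\Lambda$ if $u(\exp Z\cdot q)=e^{i\xi(Z)}u(q)$ for all $Z\in\mathfrak t$ and $q\in M$. In that case $Zu=i\xi(Z)u$. A function of nonzero weight has integral zero.

(ii) An element $B\in\operatorname{Sym}^2(\mathfrak t\otimes\mathbb C)$ is a complex valued bilinear form on $\mathfrak t^*$, and also a $T$-invariant contravariant tensor field on $M$. If $u,v$ have weights $\xi,\eta$, then
$$B(du,d\bar v)=B(\xi,\eta)\,u\bar v.\tag{1}$$

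(iii) For a Riemannian metric $g$ on $M$, define a function $w_g$ and a contravariant tensor field $A_g$ by
$$d\mathrm{vol}_g=w_g\,dV,\qquad A_g=w_g\,g^{-1}.$$

**Theorem 1.2.** *Let $g,g'$ be Riemannian metrics on $M$. Assume that*
$$\begin{aligned}A_g&=A_0+\operatorname{Re}(fB),&\qquad w_g&=w_0+\operatorname{Re}(f\delta),\\ A_{g'}&=A_0+\operatorname{Re}(f\bar B),& w_{g'}&=w_0+\operatorname{Re}(f\bar\delta),\end{aligned}\tag{$*$}$$
*where $A_0$ and $w_0$ are real and $T$-invariant, $f$ is a smooth function of some weight $\chi\ne0$, and $B\in\operatorname{Sym}^2(\mathfrak t\otimes\mathbb C)$ and $\delta\in\mathbb C$ are constant. Then $(M,g)$ and $(M,g')$ are isospectral.*

*Proof.* Let $\mathcal H$ be the complex Sobolev space $H^1(M)$, or $H^1_0(M)$ in the Dirichlet case. Give it the norm defined by some $T$-invariant metric. Then $\mathcal H$ is the orthogonal sum of the subspaces $\mathcal H_\xi$ of functions of weight $\xi\in\Lambda$.

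Fix $\lambda\in\mathbb R$ and consider the bounded Hermitian form
$$Q(u,v)=\int_M\big(A_g(du,d\bar v)-\lambda w_g\,u\bar v\big)\,dV$$
on $\mathcal H$. Its null space $\{u\mid Q(u,\cdot)=0\}$ is the $\lambda$-eigenspace of $\Delta_g$. Define $Q'$ in the same way using $g'$. It suffices to find an automorphism of $\mathcal H$ which carries $Q$ to $Q'$.

Let $u\in\mathcal H_\xi$ and $v\in\mathcal H_\eta$. By $(*)$, the integrands of $Q(u,v)$ and $Q'(u,v)$ are sums of three functions, of weights $\xi-\eta$ and $\xi-\eta\pm\chi$. So both integrals vanish unless $\eta-\xi\in\{0,\chi,-\chi\}$.

If $\eta=\xi$, only $A_0$ and $w_0$ contribute, and $Q(u,v)=Q'(u,v)$. If $\eta=\xi+\chi$, then (1) gives
$$Q(u,v)=\tfrac12\beta_\xi\int_Mfu\bar v\,dV,\qquad Q'(u,v)=\tfrac12\bar\beta_\xi\int_Mfu\bar v\,dV,$$
where $\beta_\xi=B(\xi,\xi+\chi)-\lambda\delta$. Here we used that $\xi$, $\chi$ and $\lambda$ are real.

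Since $\chi\ne0$, each coset of $\mathbb Z\chi$ in $\Lambda$ is a copy of $\mathbb Z$. Proceeding recursively in both directions along each coset, choose numbers $c_\xi$ of modulus one with
$$c_{\xi+\chi}=c_\xi\,\bar\beta_\xi/\beta_\xi\quad\text{if }\beta_\xi\ne0,\qquad c_{\xi+\chi}=c_\xi\quad\text{if }\beta_\xi=0.$$
Then $c_\xi\,\bar c_{\xi+\chi}\,\bar\beta_\xi=\beta_\xi$ for all $\xi$.

Let $V_\lambda$ be the unitary operator on $\mathcal H$ which acts on $\mathcal H_\xi$ as multiplication by $c_\xi$. We have $Q'(V_\lambda u,V_\lambda v)=Q(u,v)$ for $\eta=\xi$ and for $\eta=\xi+\chi$. The case $\eta=\xi-\chi$ follows by Hermitian symmetry, and in all other cases both sides vanish. By continuity the identity holds on all of $\mathcal H$. So $V_\lambda$ maps the $\lambda$-eigenspace of $\Delta_g$ isomorphically onto that of $\Delta_{g'}$. ∎

**Remarks 1.3.**

(i) Working with the weight decomposition of $H^1$ follows Schueth's proof [14, Theorem 1.4] of Gordon's theorem [5]. There the metrics are $T$-invariant, and each weight space is transplanted by a diffeomorphism. Here each weight space is only multiplied by a number, which may depend on $\lambda$ when $\delta\ne0$.

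(ii) In local coordinates in which $dV$ is Lebesgue measure, every metric satisfies $\det A_g=w_g^{\,n-2}$. The difficulty in applying Theorem 1.2 is to reconcile this nonlinear identity with $(*)$.

(iii) For $n=2$ the theorem gives only isometric pairs. To see this, we may assume that the action is effective.

If $\dim T=2$, then $M\cong T$. A suitable map $q\mapsto q_0-q$ takes $f$ to $\bar f$, and hence $g$ to $g'$.

If $\dim T=1$, then $B$ has rank at most one, so $\det A_g$ is an affine function of $\operatorname{Re}(fB)$ with nonzero slope. The identity $\det A_g=1$ forces $fB=0$. Then $g$ and $g'$ differ by the action of an element of $T$.

### 1.2 Flat tubes

From now on $T$ is two-dimensional and acts effectively, and $n=\dim M\ge3$. Since $T$ is abelian and $M$ is connected, the free orbits are dense in $M$.

**Lemma 1.4.** *Let $g_0$ be a $T$-invariant metric, and let $O$ be a free orbit in the interior of $M$. There is a $T$-invariant metric $g_1$, arbitrarily $C^0$-close to $g_0$ and equal to $g_0$ outside an arbitrarily small neighbourhood of $O$, with the following property. A neighbourhood $U$ of $O$ is equivariantly diffeomorphic to $T\times\Omega$, where $\Omega\subset\mathbb R^{n-2}$ is a ball about $0$, and*
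$$g_1=dx^2+d\theta^2+|dy|^2\quad\text{on }U.$$
*Here $y$ is the coordinate on $\Omega$, and $x,\theta$ are linear coordinates on $\mathfrak t$ such that some positive multiple of $dx$ lies in $\Lambda$.*

*Proof.* The metric of $O$ defines a scalar product on $\mathfrak t$. Choose orthonormal linear coordinates $x,\theta$ with $dx$ proportional to a nonzero element of $\Lambda$. The normal exponential map of $O$ gives product coordinates in which $g_0$ equals $dx^2+d\theta^2+|dy|^2$ along $O$. Interpolate between these two metrics, using a cutoff function of $y$ with small support. ∎

We call such a $U$ a *flat tube*. We call $m>0$ *admissible* if $m\,dx\in\Lambda$, so that $e^{imx}$ is a well defined function on $U$ of weight $m\,dx$. There are arbitrarily large admissible $m$. We always take $dV=d\mathrm{vol}_{g_1}$.

## 2. Three-dimensional examples

For $n=3$ the constraint in Remark 1.3(ii) reads $w_g=\det A_g$. We satisfy it by taking $B$ of rank one. The two metrics are then distinguished by the first order term of their scalar curvatures.

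### 2.1 The isospectral metrics

**Notation 2.1.** Let $\tau_\pm=1\pm i$. Let $\nu=r(y)e^{imx}$, where $r$ is smooth and complex valued with $|r|<1/3$. Put
$$h_\pm=dx^2+d\theta^2+\operatorname{Re}\big(\nu\,(d\theta+\tau_\pm dx)^2\big),\qquad g_\pm=\det(h_\pm)\,dy^2+h_\pm,\tag{2}$$
where the determinant is taken in the coordinates $x,\theta$. The bound on $r$ makes $h_\pm$ positive definite. We use (2) in two situations:

(a) $M=T^3=\mathbb R^3/2\pi\mathbb Z^3$, the torus $T$ acts by translating $(x,\theta)$, $m=1$, and $r$ is $2\pi$-periodic. Here $g_1$ is the standard flat metric.

(b) $U$ is a flat tube in a three-manifold $(M,g_1)$, $m$ is admissible, and $r$ has compact support in $\Omega$. We extend $g_\pm$ to $M$ by $g_1$.

**Proposition 2.2.** *In both situations, $g_+$ and $g_-$ are isospectral.*

*Proof.* Write $\tau=\tau_\pm$ and $h=h_\pm$. We have
$$h_{xx}=1+\operatorname{Re}(\tau^2\nu),\qquad h_{x\theta}=\operatorname{Re}(\tau\nu),\qquad h_{\theta\theta}=1+\operatorname{Re}\nu.$$
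Using $2\operatorname{Re}a\operatorname{Re}b=\operatorname{Re}(ab)+\operatorname{Re}(a\bar b)$, we get
$$\operatorname{Re}(\tau^2\nu)\operatorname{Re}\nu-(\operatorname{Re}\tau\nu)^2=\tfrac12|\nu|^2\big(\operatorname{Re}\tau^2-|\tau|^2\big)=-|r|^2.$$
Since $\det g_\pm=(\det h)^2$, it follows that
$$w_{g_\pm}=\det h=1-|r|^2+\operatorname{Re}\big(\nu(1+\tau^2)\big).\tag{3}$$
Moreover, $(\det h)\,h^{-1}$ is the adjugate of the $2\times2$ matrix $h$, which depends linearly on $h$. Hence
$$A_{g_\pm}=\partial_y^2+(\det h)\,h^{-1}=\partial_x^2+\partial_\theta^2+\partial_y^2+\operatorname{Re}\big(\nu\,(\partial_x-\tau\partial_\theta)^2\big),$$
where squares of vector fields denote symmetric tensors.

Because $\tau_-=\bar\tau_+$, condition $(*)$ holds with
$$A_0=g_1^{-1},\quad w_0=1-|r|^2,\quad f=\nu,\quad B=(\partial_x-\tau_+\partial_\theta)^2,\quad\delta=1+2i.$$
In situation (b), $r$ and $\nu$ are extended by zero. Now apply Theorem 1.2. ∎

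### 2.2 Curvature properties

**Lemma 2.3.** *Let $\rho:\mathbb R\to\mathbb C$ be smooth, with $\rho,\rho',\rho''$ bounded. Let $G_\pm$ be the metrics (2) on $\mathbb R^3$ with $\nu=\varepsilon\rho(y)e^{ix}$. Then, as $\varepsilon\searrow0$,*
$$\sup\operatorname{scal}^{G_\pm}=\varepsilon\sup|L_\pm\rho|+O(\varepsilon^2),\qquad\text{where}\quad L_\pm\rho=(2\pm2i)\rho-(1\pm2i)\rho''.$$

*Proof.* Write $G_\pm$ as the euclidean metric plus a tensor $k$, so that $\|k\|_{C^2}=O(\varepsilon)$. By the linearization of the scalar curvature [1, Theorem 1.174],
$$\operatorname{scal}=\sum_{a,b}\big(\partial_a\partial_bk_{ab}-\partial_a^2k_{bb}\big)+O(\varepsilon^2)$$
uniformly on $\mathbb R^3$. Since $k$ is independent of $\theta$ and $k_{xy}=0$, the sum equals
$$-\partial_x^2(k_{\theta\theta}+k_{yy})-\partial_y^2(k_{xx}+k_{\theta\theta}).$$
We have $k_{xx}=\operatorname{Re}(\tau_\pm^2\nu)$ and $k_{\theta\theta}=\operatorname{Re}\nu$. By (3), $k_{yy}=\operatorname{Re}((1+\tau_\pm^2)\nu)-\varepsilon^2|\rho|^2$. Inserting $\tau_\pm^2=\pm2i$ gives
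$$\operatorname{scal}^{G_\pm}=\varepsilon\operatorname{Re}\big(e^{ix}L_\pm\rho(y)\big)+O(\varepsilon^2).$$
Now maximize over $x$ and $y$. ∎

Consider the profile
$$\rho_0(y)=1+(1-i)\cos y.$$
We compute
$$L_+\rho_0=2+2i+(7+i)\cos y,\qquad L_-\rho_0=2-2i-(1+7i)\cos y.$$
Both moduli are convex functions of $\cos y$, so it suffices to compare the values at $\cos y=\pm1$. Both maxima are attained at $y=0$:
$$\max|L_+\rho_0|=|9+3i|=\sqrt{90},\qquad\max|L_-\rho_0|=|1-9i|=\sqrt{82}.\tag{4}$$

**Theorem 2.4.** *Let $g_\pm$ be the real analytic metrics (2) on $T^3$ with*
$$\nu=\varepsilon\big(1+(1-i)\cos y\big)e^{ix}.$$
*For all sufficiently small $\varepsilon>0$ they are isospectral, and*
$$\max\operatorname{scal}^{g_+}=\sqrt{90}\,\varepsilon+O(\varepsilon^2),\qquad\max\operatorname{scal}^{g_-}=\sqrt{82}\,\varepsilon+O(\varepsilon^2).$$
*Moreover, no nonempty open subset of $(T^3,g_+)$ is isometric to an open subset of $(T^3,g_-)$.*

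*Proof.* The first two assertions follow from Proposition 2.2, Lemma 2.3 and (4).

Every isometry between connected open subsets of two complete, simply connected, real analytic Riemannian manifolds extends to a global isometry [8, Chapter VI, Corollary 6.4]. So isometric open subsets would give isometric universal coverings. This is impossible, since the maxima of the scalar curvatures differ. ∎

### 2.3 The three-sphere and other three-manifolds

**Theorem 2.5.** *The Main Theorem holds for $n=3$.*

*Proof.* We first replace $\rho_0$ by a compactly supported profile. Choose $\psi\in C_c^\infty(\mathbb R)$ with $0\le\psi\le1$ and $\psi(0)=1$, and put $\rho(y)=\psi(y/R)\rho_0(y)$. Then
$$L_\pm\rho=\psi(y/R)\,L_\pm\rho_0+O(1/R)$$
uniformly in $y$. By (4) we can fix $R$ such that $\max|L_+\rho|>\max|L_-\rho|>0$. By Lemma 2.3, for every sufficiently small $\varepsilon>0$ the numbers $K_\pm=\max\operatorname{scal}^{G_\pm}$ satisfy $K_+>K_->0$. Fix such an $\varepsilon$.

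Choose $g_1$ and a flat tube $U$ as in Lemma 1.4. For large admissible $m$, the function $r(y)=\varepsilon\rho(my)$ has compact support in $\Omega$. The associated metrics $g_\pm$ on $M$ are isospectral by Proposition 2.2.

The dilation $(x,\theta,y)\mapsto m(x,\theta,y)$ pulls $G_\pm$ back to $m^2g_\pm$. So the maximum of $\operatorname{scal}^{g_\pm}$ on $U$ is $m^2K_\pm$. Outside $U$ both metrics equal $g_1$, which does not depend on $m$. For large $m$ we conclude that
$$\max_M\operatorname{scal}^{g_+}=m^2K_+>m^2K_-=\max_M\operatorname{scal}^{g_-}.$$
In particular, the metrics are not locally isometric. Finally, $g_\pm-g_1$ is supported in $U$ and has $C^0$-norm $O(\varepsilon)$, uniformly in $m$. ∎

**Remarks 2.6.**

(i) The theorem applies to $S^3\subset\mathbb C^2$ with its standard torus action, and to lens spaces, $S^2\times S^1$, $T^3$ and the solid torus.

(ii) In the four-dimensional pairs of [13], the two scalar curvatures always have the same range [13, Theorem 2.11]. Multiplying our examples by a circle gives four-dimensional pairs for which the ranges differ.

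(iii) Our metrics on $S^3$ approximate the round metric only in the $C^0$-topology. We do not obtain metrics of positive sectional curvature.

## 3. Examples in all higher dimensions

In this chapter we satisfy the constraint of Remark 1.3(ii) by keeping the volume element fixed, so that $\delta=0$. For $n\ge4$, the curvature of a connection on the flat tube then allows us to distinguish the two metrics.

### 3.1 Metrics with fixed volume element

**Notation 3.1.** Let $U=T\times\Omega$ be a flat tube in $(M,g_1)$, where $n\ge3$. Let $\alpha=\sum_j\alpha_j\,dy_j$ be a complex $1$-form on $\Omega$. Let $\mu$ be a complex function on $U$ which is independent of $\theta$, and whose modulus depends only on $y$. Assume that $\alpha$ and $\mu$ are smooth with compact support. Put
$$\omega=dx+i\,d\theta+\alpha,\qquad s=\sqrt{1+|\mu|^2},\qquad g_\mu=|dy|^2+s\,\omega\bar\omega+\operatorname{Re}(\mu\,\omega^2),$$
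and extend $g_\mu$ to $M$ by $g_1$. We write
$$Z=\partial_x+i\partial_\theta,\qquad X_j=\partial_j-(\operatorname{Re}\alpha_j)\partial_x-(\operatorname{Im}\alpha_j)\partial_\theta,\qquad F_{jk}=\partial_j\alpha_k-\partial_k\alpha_j,$$
where $\partial_j=\partial/\partial y_j$.

**Lemma 3.2.** *We have $w_{g_\mu}=1$. On $U$,*
$$g_\mu^{-1}=\sum_jX_j^2+s(\partial_x^2+\partial_\theta^2)-\operatorname{Re}(\mu Z^2),\tag{5}$$
$$\operatorname{scal}^{g_\mu}=\operatorname{Re}(\partial_x^2\mu)-\frac14\sum_{j,k}\Big(s|F_{jk}|^2+\operatorname{Re}(\mu F_{jk}^2)\Big)-\frac12\sum_j\Big(|X_j\mu|^2-(\partial_js)^2\Big).\tag{6}$$

*Proof.* The frame $\partial_x,\partial_\theta,X_j$ is dual to $\operatorname{Re}\omega,\operatorname{Im}\omega,dy_j$. In this frame, $g_\mu$ is the direct sum of an identity matrix and the matrix
$$h=\begin{pmatrix}s+\operatorname{Re}\mu&-\operatorname{Im}\mu\\-\operatorname{Im}\mu&s-\operatorname{Re}\mu\end{pmatrix},\qquad\det h=1.$$
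This gives $w_{g_\mu}=1$ and (5).

The projection $U\to\Omega$ is a Riemannian submersion onto a flat base, and the $X_j$ form an orthonormal horizontal frame. They commute with $\partial_x$ and $\partial_\theta$. Thus the second fundamental form of the fibers in the direction $X_j$ is, up to sign, $\frac12X_jh$. Its trace vanishes because $\det h=1$, so the fibers are minimal. O'Neill's formulas [1, Corollary 9.37] therefore give
$$\operatorname{scal}^{g_\mu}=\operatorname{scal}^h-\frac14\sum_{j,k}\big|[X_j,X_k]\big|^2-\frac14\sum_j\operatorname{tr}\big((h^{-1}X_jh)^2\big).$$

We evaluate the three terms. On a fiber, put $E=h_{\theta\theta}$. After a local change of $\theta$, the metric $h$ takes the form $dx^2/E+E\,d\theta^2$. Hence $\operatorname{scal}^h=-\partial_x^2E=\operatorname{Re}(\partial_x^2\mu)$.

Next, $[X_j,X_k]$ is vertical and $\omega([X_j,X_k])=-F_{jk}$. So its squared norm is $s|F_{jk}|^2+\operatorname{Re}(\mu F_{jk}^2)$.

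Finally, $h^{-1}X_jh$ is a traceless $2\times2$ matrix. So the trace of its square is
$$-2\det(X_jh)=2\big(|X_j\mu|^2-(\partial_js)^2\big).$$
This proves (6). ∎

**Proposition 3.3.** *Let $\nu=r(y)e^{imx}$ with $m$ admissible, and let $\mu_0=\mu_0(y)$. Assume that $r$ and $\mu_0$ are smooth, have compact support in $\Omega$, and satisfy $r\mu_0=0$. Then the metrics*
$$g_+=g_{\mu_0+\nu},\qquad g_-=g_{\mu_0+\bar\nu},$$
*formed with the same $\alpha$, satisfy $(*)$ with $f=-\nu$, $B=Z^2$, $\delta=0$ and $w_0=1$. In particular, they are isospectral.*

*Proof.* For both metrics, $s=\sqrt{1+|\mu_0|^2+|r|^2}$, which depends only on $y$. The claim follows from (5), since $\operatorname{Re}(\bar\nu Z^2)=\operatorname{Re}(\nu\bar Z^2)$. ∎

### 3.2 The maximum of the scalar curvature

For a metric $g$ on $M$, let $\kappa(g)$ be the largest value of $\Delta_g\operatorname{scal}^g$ on the set where $\operatorname{scal}^g$ is maximal. Locally isometric metrics have the same maximal scalar curvature, and consequently the same $\kappa$. The use of this set to distinguish isospectral metrics goes back to [13].

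**Example 3.4.** Let $n\ge4$. Choose a ball $\Omega'$ about $0$, of radius less than $1$, whose closure lies in $\Omega$. Choose $\psi\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$, and a nonzero function $\rho\in C_c^\infty(\Omega')$ with $\rho\ge0$. For fixed $\varepsilon>0$ and admissible $m$, let $g_\pm$ be the metrics of Proposition 3.3 with
$$\alpha=\varepsilon\psi(y)\,(1+y_1+iy_1y_2)\,dy_2,\qquad r=\rho/m,\qquad\mu_0=0.$$

**Proposition 3.5.** *For large admissible $m$, the scalar curvatures of $g_+$ and $g_-$ have the same maximum. It is attained only where $r>0$, and it tends to infinity with $m$. Moreover, $\kappa(g_-)>\kappa(g_+)$.*

*Proof.* Put $a=\operatorname{Re}\alpha$. On $\Omega'$ we have $a=\varepsilon(1+y_1)\,dy_2$. The only nonzero components of $F$ there are $F_{12}=-F_{21}=\varepsilon(1+iy_2)$. On $\Omega'$ write
$$m^2+\tfrac14\sum_{j,k}F_{jk}^2=m^2+\tfrac12\varepsilon^2(1+iy_2)^2=:c\,e^{i\gamma},\qquad c>0,\quad|\gamma|<\pi/2.$$
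Then
$$\tan\gamma=\frac{\varepsilon^2y_2}{m^2+\frac12\varepsilon^2(1-y_2^2)},$$
which has positive derivative with respect to $y_2$. Therefore
$$\langle a,d\gamma\rangle>0\quad\text{on }\Omega'.\tag{7}$$

Put $p=cr$, extended by zero outside $\Omega'$. Formula (6) with $\mu=re^{\pm imx}$ becomes
$$\operatorname{scal}^{g_\pm}=b(y)-p(y)\cos\Phi_\pm,\qquad\Phi_\pm=mx\pm\gamma(y),$$
where
$$b=-\tfrac14s\sum_{j,k}|F_{jk}|^2-\tfrac12\big(|dr|^2+m^2r^2|a|^2-|ds|^2\big).$$
As $m\to\infty$, the function $b$ stays bounded, while $\max p\to\infty$. Outside $U$ the metrics do not depend on $m$.

So for large $m$ both maxima equal $\max(b+p)$, and this number tends to infinity. The set $Y\subset\Omega$ where $b+p$ is maximal is a compact subset of $\{r>0\}$. The scalar curvature of $g_\pm$ is maximal exactly at the points with $y\in Y$ and $\cos\Phi_\pm=-1$. Such points exist over every $y\in Y$.

At these points the differential of the scalar curvature vanishes. Since the scalar curvature is independent of $\theta$, formula (5) gives
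$$-\Delta\operatorname{scal}=\sum_jX_j(X_j\operatorname{scal})+(s-r\cos mx)\,\partial_x^2\operatorname{scal}.$$
There we have $\sin\Phi_\pm=0$ and $\cos mx=-\cos\gamma$. Also $X_j\Phi_\pm=-ma_j\pm\partial_j\gamma$. Hence
$$\Delta\operatorname{scal}^{g_\pm}=-\sum_j\partial_j^2(b+p)+p\,\Big(|ma\mp d\gamma|^2+m^2(s+r\cos\gamma)\Big).$$
The right hand side depends only on $y$ and the sign. Its value for $g_-$ exceeds its value for $g_+$ by $4mp\,\langle a,d\gamma\rangle$, which is positive on $Y$ by (7). Taking the maximum over $Y$ gives $\kappa(g_-)>\kappa(g_+)$. ∎

**Proof of the Main Theorem.** The case $n=3$ is Theorem 2.5. For $n\ge4$, choose $g_1$ and $U$ by Lemma 1.4, and take the metrics of Example 3.4 with $m$ large. They are isospectral by Proposition 3.3 and not locally isometric by Proposition 3.5. They equal $g_1$ outside $U$, and their $C^0$-distance from $g_1$ is $O(\varepsilon+1/m)$. ∎

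## 4. Conformally equivalent examples on spheres

When $\delta=0$, condition $(*)$ survives multiplication of both metrics by a $T$-invariant function. We place $g_+$ and $g_-$ in two tubes which are exchanged by an involution, and then rescale one of the tubes.

### 4.1 Exchanging two tubes

**Notation 4.1.** Let $n\ge3$ and $S^n\subset\mathbb C^2\times\mathbb R^{n-3}$. Define a torus action and an involution by
$$(x,\theta)\cdot(z_1,z_2,t)=\big(e^{i(x+\theta)}z_1,\;e^{i(x-\theta)}z_2,\;t\big),\qquad\iota(z_1,z_2,t)=(z_2,z_1,t).$$
Every even $m>0$ is admissible. Conjugation by $\iota$ acts on $\mathfrak t$ as $(x,\theta)\mapsto(x,-\theta)$. So $\iota$ exchanges $Z$ and $\bar Z$, and it preserves the weight $m\,dx$.

Choose a tube $U$ about a free orbit such that $\overline U\subset\{0<|z_1|<|z_2|\}$. Identify it with $T\times\Omega$, where $\Omega$ is the ball of radius $2$. By changing the round metric near $\overline U$ and $\iota\overline U$ only, we obtain a metric $g_1$ which is invariant under $T$ and $\iota$, and for which $U$ is a flat tube. Choose a smooth $T$-invariant function $\varphi>0$ which equals $2$ on $\iota U$, and equals $1$ outside a small neighbourhood of $\iota\overline U$, in particular on $U$.

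Given a pair $g_\pm$ as in Proposition 3.3, define
$$g=\begin{cases}g_+&\text{on }U,\\ \iota^*g_-&\text{on }\iota U,\\ g_1&\text{elsewhere.}\end{cases}$$
Then $\iota^*g$ equals $g_-$ on $U$ and $\iota^*g_+$ on $\iota U$.

**Proposition 4.2.** *The conformally equivalent metrics $\varphi g$ and $(\varphi\circ\iota)g$ are isospectral.*

*Proof.* The second metric is isometric to $\varphi\,\iota^*g$ via $\iota$. Extend $\nu$ by zero, and put $\tilde f=-\nu-\nu\circ\iota$. This function has weight $m\,dx$. By Proposition 3.3, and because $\iota$ exchanges $Z$ and $\bar Z$, we have
$$A_g=\tilde A_0+\operatorname{Re}(\tilde fZ^2),\qquad A_{\iota^*g}=\tilde A_0+\operatorname{Re}(\tilde f\bar Z^2),\qquad w_g=w_{\iota^*g}=1,$$
for one and the same $T$-invariant tensor $\tilde A_0$.

Multiplying a metric by $\varphi$ multiplies $A$ by $\varphi^{n/2-1}$ and $w$ by $\varphi^{n/2}$. So $\varphi g$ and $\varphi\,\iota^*g$ satisfy $(*)$ with $f=\varphi^{n/2-1}\tilde f$, $B=Z^2$ and $\delta=0$. ∎

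### 4.2 Local non-isometry

**Theorem 4.3.** *For every $n\ge3$, the sphere $S^n$ carries two conformally equivalent metrics which are isospectral and not locally isometric.*

*Proof.* By Proposition 4.2, it suffices to choose $g_\pm$ such that $\varphi g$ and $\hat g:=\varphi\,\iota^*g$ are not locally isometric.

*The case $n\ge4$.* Take $g_\pm$ from Example 3.4, with $m$ large. For both $\varphi g$ and $\hat g$, the maximal scalar curvature on $\iota U$ is half of that on $U$. Elsewhere the scalar curvature is bounded independently of $m$. Thus the maxima are attained only in $U$, and Proposition 3.5 gives
$$\kappa(\varphi g)=\kappa(g_+)<\kappa(g_-)=\kappa(\hat g).$$

*The case $n=3$.* Here $\Omega=(-2,2)$. Choose a smooth function $\rho\ge0$ with $\{\rho>0\}=(-1,0)$. Choose a smooth real function $\sigma$, supported in $[0,1]$, with $\sigma'>0$ on $(0,\frac12)$. In Proposition 3.3 take
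$$\alpha=0,\qquad\nu=\rho(y)e^{i(2x+y)},\qquad\mu_0=i\sigma(y).$$
By (6), both $g_+$ and $g_-$ satisfy
$$\operatorname{scal}=\begin{cases}0,&-2<y<-1,\\ b(y)-4\rho(y)\cos(2x+y),&-1<y<0,\\ -\dfrac{\sigma'^2}{2(1+\sigma^2)}<0,&0<y<\frac12,\end{cases}\tag{8}$$
for some function $b$. Put $P=T\times(-1,0)$ and $O=T\times\{0\}$. Suppose that $\Psi$ is an isometry from a small neighbourhood of a point $q\in O$ in $(S^3,\varphi g)$ onto an open subset of $(S^3,\hat g)$.

We first show that $\Psi(q)\in O\cup\iota O$. For either metric, consider the set where the scalar curvature vanishes to infinite order. By (8) this set misses $P\cup\iota P$. At all other points the metric agrees to infinite order with a $T$-invariant one, so the set is $T$-invariant. It also misses the two circle orbits, near which the metric is round.

Near $q$, this set equals $O$ by (8). Hence $\Psi$ maps a piece of $O$ onto a piece of a free orbit. For both metrics, the surfaces parallel to a free orbit are again orbits. So $\Psi$ maps pieces of the orbits $T\times\{y\}$, for $y$ near $0$, to pieces of orbits.

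For $y<0$ the scalar curvature is not constant on these pieces, so their images lie in $P\cup\iota P$. Thus $\Psi(q)$ lies in the boundary of $P\cup\iota P$. The first and third lines of (8) exclude $T\times\{-1\}$ and its image under $\iota$. This proves that $\Psi(q)\in O\cup\iota O$.

Suppose that $\Psi(q)\in\iota O$. Then $\iota\circ\Psi$ is a local isometry from $g_+$ to $2g_+$ which preserves $O$ and the side $y<0$. It preserves the geodesics normal to $O$, and so it has the form
$$(x,\theta,y)\mapsto\big(E(x,\theta),\,y/\sqrt2\big),$$
where $E$ is a euclidean similarity of ratio $1/\sqrt2$. Fix a small $y<0$ and compare scalar curvatures using (8). Up to additive constants, one side is a nonzero eigenfunction of $-\partial_x^2-\partial_\theta^2$ with eigenvalue $4$, and the other is one with eigenvalue $2$. This is impossible.

So $\Psi(q)\in O$, and $\Psi$ is a local isometry from $g_+$ to $g_-$. As before, it has the form $(x,\theta,y)\mapsto(E(x,\theta),y)$, where now $E$ is a euclidean motion. Write $z=x+i\theta$. For all small $y<0$ we obtain
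$$E^*\operatorname{Re}\big(e^{iy}e^{2ix}d\bar z^2\big)=\operatorname{Re}\big(e^{iy}e^{2ix}dz^2\big).$$
Varying $y$ gives $E^*(e^{2ix}d\bar z^2)=e^{2ix}dz^2$. Therefore $E$ reverses orientation, and $x\circ E-x$ is constant. So the linear part of $E$ is $(x,\theta)\mapsto(x,-\theta)$.

For small $y>0$, however, $E$ must preserve the nonzero tensor $\operatorname{Re}(i\sigma\,dz^2)=-2\sigma\,dx\,d\theta$, whereas this reflection changes its sign. This contradiction shows that $\Psi$ does not exist. ∎

**Remark 4.4.** For $n=3$, the conformally equivalent metrics of Theorem 4.3 fail to be locally isometric only along finitely many tori. Away from the boundary of $P\cup\iota P$, the metrics $\varphi g$ and $\hat g$ either coincide or are locally related by $\theta\mapsto-\theta$. The three-dimensional pairs of Chapter 2 differ more strongly: there the scalar curvature of $g_+$ exceeds $\max\operatorname{scal}^{g_-}$ on a nonempty open set.
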